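# The standard conjectures and the motive of hyper-Kähler sixfolds of OG6 type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Grothendieck's standard conjectures for every projective hyper-Kähler manifold of OG6 type, the last known deformation type for which they were open. The homological motive of such a manifold is cut out of the cube of a K3 surface. This reduces the Hodge conjecture for all its powers to powers of a K3 surface. The proof uses Rapagnetta's double cover of O'Grady's sixfold to construct stable sheaves that deform even where the cover does not.

## 1. Introduction

We work over $\mathbb C$, with rational cohomology. A class of *degree $k$* lies in $H^{2k}$, and $T(X)\subset H^2(X)$ is the transcendental part.

**Previous results.** The Lefschetz standard conjecture is known for three of the four known deformation types of projective hyper-Kähler manifolds:

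- $K3^{[n]}$ type, by Charles–Markman [CM];
- generalized Kummer type, by Foster and Donovan–Wang–Zhang (see [WW, Prop. 4.3]);
- OG10 type, by Hartlieb–Shah [HS].

The Hodge conjecture is known for generalized Kummer type [FF2, WW].

For OG6 type, Floccari [Fl] treated resolutions of moduli spaces of sheaves on abelian surfaces. The best result I know is due to Floccari–Fu [FF1]. They prove the Hodge conjecture for all powers of the crepant resolutions of locally trivial deformations of those moduli spaces. These form divisors in the five-dimensional moduli spaces of polarized OG6 manifolds. For the general member, only the weaker statement that the André motive is abelian was known [FFZ].

**Theorem A.** *Let $X$ be any projective hyper-Kähler manifold of OG6 type. There is a projective K3 surface $S$ with the following properties.*

1. *There is a Hodge similarity $T(X)\cong T(S)$ which, together with its inverse, is induced by an algebraic cycle.*
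2. *The homological motive of $X$ is a direct summand of a finite sum of Tate twists of the motive of $S^3$.*

*Moreover, $X$ satisfies the Lefschetz standard conjecture, and hence all the standard conjectures.*

**Corollary B.**

1. *The standard conjectures hold for all projective hyper-Kähler manifolds of known deformation type.*
2. *The Hodge conjecture for $S^{3n}$ implies it for $X^n$. It holds for $X$ if $\operatorname{End}_{\rm Hdg}T(X)=\mathbb Q$ and $\dim T(X)\ge4$. This includes the very general member of every polarized family.*
3. *Granting the Hodge conjecture for products of K3 surfaces, proved in the preprint [OA], the Hodge conjecture holds for every finite product of projective OG6 manifolds and K3 surfaces.*

Only the last statement uses [OA].

**Method.** Rapagnetta [R] studies O'Grady's sixfold through its Lagrangian fibration over $|2\Theta|$ and a rational double cover by a moduli space of sheaves on a Kummer surface. Mongardi–Rapagnetta–Saccà [MRS] completed this cover, and [Fl, FF1] use it. It exists only along a divisor in moduli.

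We descend tautological bundles from the cover. Descent changes the second Chern class by a term supported on the branch divisor. For suitable bundles this term exactly cancels the part of $c_2$ that obstructs deformation. We obtain a sheaf of rank 8 on $X\times Z\times Z$, with $Z$ a K3 surface, and two families of sheaves of rank 4 on $X$. Their Chern classes generate $H^*(X)$.

The use of Verbitsky's hyperholomorphic sheaves to produce cycles is due to Markman [M3, M4, CM]. The stability argument by spectral covers goes back to Friedman–Morgan–Witten [FMW]. Lagrangian fibrations are used for a similar purpose by Bottini, Kapustka–Kapustka and Hartlieb–Shah (see [HS]).

## 2. Deforming sheaves

Let $X$ be of OG6 type. Put $V=H^2(X)$, with Beauville–Bogomolov form $q$ and dual tensor $\mathbf q\in V\otimes V$. The algebra $\mathfrak g=\mathfrak{so}(V)$ acts on $H^*(X)$ as part of the Looijenga–Lunts–Verbitsky (LLV) algebra.

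By [GKLR], the LLV decomposition of $H^*(X)$ is $V_{(3)}\oplus V_{(1,1,1)}\oplus V_{(1)}^{135}\oplus\mathbb Q^{240}$. Each irreducible summand is generated over $\operatorname{Sym}V$ by its lowest-degree part. Hence
$$H^4(X)=\operatorname{Sym}^2V\oplus M\oplus W,\qquad N:=H^6(X)^{\mathfrak g},\tag{2.1}$$
where $M\cong\Lambda^2V$ is irreducible, $W$ is trivial of dimension 135, and $\dim N=240$. **The ring $H^*(X)$ is generated by $V$, $M$, $W$ and $N$.**

For a sheaf $\mathcal E$ of rank $r>0$ put
$$\kappa(\mathcal E)=\tfrac1r\operatorname{ch}(\mathcal E)\,e^{-c_1(\mathcal E)/r}=1+\kappa_2+\kappa_3+\cdots .$$

Let $Z_1,\dots,Z_k$ be K3 surfaces, where $k\ge0$. Let $\varphi_i:V\to H^2(Z_i)$ be Hodge morphisms with $\varphi_i(a)^2=4q(a)$. Let $\mathfrak g$ act on $H^*(Z_i)$ through $\varphi_i(V)$, and trivially on its orthogonal complement.

Call a real class $\omega$ *admissible* if $\omega$ and all $\varphi_i(\omega)$ are Kähler. Call it *generic* if no nonzero element of $\mathrm{NS}(X)$ is orthogonal to it.

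**Proposition 2.1.** *Let $\mathcal E$ be a reflexive sheaf on $X\times\prod Z_i$ with $\mathfrak g$-invariant $\kappa_2(\mathcal E)$. Suppose it is slope stable for $\omega+\sum\varphi_i(\omega)$, with $\omega$ admissible and generic.*

*(a) $\mathcal E$ is locally free outside codimension 4, and $\kappa_j(\mathcal E)$ is $\mathfrak g$-invariant for $j\le4$.*

*(b) Let $X'$ be any projective OG6 manifold. There are projective K3 surfaces $Z_i'$ and a factorwise deformation to $X'\times\prod Z_i'$ that transports $\kappa_j(\mathcal E)$, $j\le4$, to algebraic classes. The deformation can be chosen to depend on $\omega$ but not on $\mathcal E$.*

*Proof.* The $\varphi_i$ identify the twistor lines of the factors, and the resulting $\mathfrak{su}(2)$ lies in $\mathfrak g_{\mathbb R}$. By [BS], the sheaves
$$\mathcal A_1=\mathcal End\,\mathcal E,\qquad \mathcal A_2=(\mathcal E^{\otimes r}\otimes\det\mathcal E^{-1})^{\vee\vee}$$
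are polystable. They have $c_1=0$ and invariant $c_2$.

We use Verbitsky's theorem [V, Thm. 3.19, Claim 3.16; see also M3, §6, Lemma 7.2]. It says that the Hermite–Einstein connection of such a sheaf has $SU(2)$-invariant curvature. In every complex structure of the twistor line, this connection defines a polystable reflexive sheaf with the same singular set, and the same smooth bundle off that set.

The singular set of $\mathcal E$ equals that of $\mathcal A_1$, by Auslander–Goldman. It is therefore trianalytic, so it has even codimension. This codimension is at least 3 by reflexivity, hence at least 4.

Since $\omega$ is generic, its twistor line contains a point $X_t$ with $\operatorname{Pic}X_t=0$. At such a point, $\operatorname{Pic}Z_{i,t}$ is the lattice $\varphi_i(V)^\perp$. This lattice has no $(-2)$-vector, because it was originally orthogonal to both the period and a Kähler class.

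Thus every class in the positive cone of $X_t$ is admissible, and every line bundle on the product has degree zero for all these classes. The deformed sheaves are therefore polystable for all of them, and we may continue along any twistor line through $X_t$.

Every deformation $X'$ is reached by a chain of twistor lines whose intersection points have trivial Picard group (Verbitsky; see [M4, §5]). Along the chain, $\operatorname{ch}_j(\mathcal A_2)$ is unchanged for $j\le3$. The class $\operatorname{ch}_4$ changes only by classes of components of the singular set, which remains analytic.

Off that set, $\operatorname{ch}(\mathcal A_2)=r^r\kappa(\mathcal E)^r$. So $\kappa_j(\mathcal E)$, $j\le4$, is a combination of Chern classes of coherent sheaves on every deformation. At a very general deformation, Hodge classes are $\mathfrak g$-invariant, which proves (a). If $X'$ is projective, so are the $Z'_i$, which proves (b). ∎

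By the Fujiki relation, the degree of a class $(c_0,c_1,\dots,c_k)$ with respect to $\omega+\sum\varphi_i(\omega)$ is a positive multiple of
$$6q(c_0,\omega)+\tfrac12\sum c_i\cdot\varphi_i(\omega).$$
This expression is linear in $\omega$. We use it to define the slope $\mu_\omega$ for all $\omega$. The next lemma also holds on any single hyper-Kähler manifold.

**Lemma 2.2.** *Assume the manifolds are projective.*

*(a) If $h$ is rational, $\mathcal E$ is $\mu_h$-stable, and $\omega$ and the $\varphi_i(\omega)$ are nef, then $\mathcal E$ is $\mu_{\omega+nh}$-stable for $n\gg0$.*

*(b) Suppose $e$ and the $\varphi_i(e)$ define Lagrangian fibrations, and an admissible class exists. Suppose that on a general fibre, possibly after an étale cover, $\mathcal E$ is a sum of algebraically equivalent, pairwise non-isomorphic line bundles, permuted transitively by monodromy. Then $\mathcal E$ is $\mu_e$-stable.*

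*Proof.* (a) On subsheaves, $\mu_h$ takes discrete values and $\mu_\omega$ is bounded above.

(b) The slope $\mu_e$ is proportional to the slope on a fibre. A saturated subsheaf of the same slope restricts to the sum of a monodromy-invariant set of the line bundles. ∎

## 3. The double cover

### 3.1. Geometry

Let $(A,\Theta)$ be a very general principally polarized abelian surface, with $\Theta$ symmetric of class $\theta$. Put $\Theta_a=\Theta+a$ and $T=\theta^\perp\subset H^2(A)$. The Hodge group of $T$ is $SO_5$.

Write even classes as $(r,\lambda,s)$, with Mukai pairing $\lambda\lambda'-rs'-sr'$. Put $v=(0,2\theta,-2)$.

We use the cover of [R, MRS] in modular form. By the McKay correspondence, sheaves with a linearization of $-1$ are objects of $D^b(\operatorname{Km}A)$. Let $\mathbf v$ be the class of the pullback of a degree one line bundle on $C/\pm1$, for general $C\in|2\Theta|$. Then $\mathbf v^2=4$, and the invariant Euler characteristic of $\mathbf v$ is $-1$.

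A large volume stability condition on $A$ induces one in the distinguished component for $\operatorname{Km}A$ [MMS]. Perturb it to be $\mathbf v$-generic. The moduli space $Y$ is then projective of $K3^{[3]}$ type [BM]. It carries a universal family $\mathcal F$ of linearized Gieseker semistable sheaves.

Being simply connected, $Y$ maps to a single Albanese fibre $K$ of $M_v(A)$. The map is generically finite, hence onto. In §§3–5, $X\to K$ is O'Grady's resolution. We recall the following facts [R, LS, PR, MRS].

- $K$ is normal, and $X$ is the blow-up of its singular locus.
- The singular locus is $B/\pm1$, where $B=M_{v/2}(A)\cong A\times\hat A$. It parametrizes the sheaves $G\oplus(-1)^*G$.
- The 256 points $o=(a,\xi)\in B[2]$ correspond to $\mathcal F_o=\mathcal O_{\Theta_a}\otimes L_\xi$. The fibre of $X$ over $o$ is a quadric threefold $Q_o$.
- The exceptional divisor has class $2\delta$, with $q(\delta)=-2$ and $V=H^2(K)\perp\mathbb Q\delta$.
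- The support maps from $X$ and $Y$ to $|2\Theta|=\mathbb P^3$ are Lagrangian fibrations. We write $e$ for the hyperplane class.

The fibre of $Y\to K$ over a stable sheaf consists of its two linearizations. Over a point of $(B\setminus B[2])/\pm1$ it is a single point, since a linearization splits the Jordan–Hölder filtration. Over $o$ it is the space $P_o\cong\mathbb P^3$ of nonsplit extensions between the two linearizations of $\mathcal F_o$, in the order selected by the perturbation.

Put $Y^\circ=Y\setminus\bigcup P_o$ and $X^\circ=X\setminus\bigcup Q_o$. Removing these loci does not change $H^{\le4}$.

Changing the sign of the linearization is an involution $\iota$ of $Y^\circ$. Its quotient is $K$ minus 256 points, and its fixed locus is $\Delta=(B\setminus B[2])/\pm1$. Let $\pi:\hat Y\to Y^\circ$ be the blow-up of $\Delta$, with exceptional divisor $D$. Then $\rho:\hat Y\to X^\circ$ is the quotient by $\iota$, and $\rho^*\delta=[D]$.

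We compare classes on $\hat Y$ and omit pullbacks. The normal bundle of $\Delta$ has $c_1=0$ rationally. The tangent sequences of $\pi$ and $\rho$ therefore give
$$[\Delta]=-\delta^2,\qquad \operatorname{ch}_2(T_X)=\operatorname{ch}_2(T_Y)+3\delta^2.\tag{3.1}$$

### 3.2. Universal classes

Put $u=ve^{\theta/2}=(0,2\theta,0)$, and write
$$F=\operatorname{ch}(\mathcal F)\,e^{\theta/2+n}=u+F'+F''+\cdots$$
according to the degree on $Y$. The class $n\in H^2(Y)$ is chosen so that $(u,F')=0$.

For $t\in A[2]$, take the Chern character of the trace of $-1$ on the derived restriction of $\mathcal F$ to $Y\times\{t\}$. Multiply it by $e^n$, and call the result
$$\tau_t=b_t+c_t+\cdots,\qquad b_t\in H^2(Y),\quad c_t\in H^4(Y).$$
The involution $\iota$ fixes $F$ and changes the sign of $\tau_t$. We use the equivariant Riemann–Roch formula throughout. In it, an isolated fixed point of $-1$ on $A$ contributes its trace divided by 4.

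By [PR], $\Phi(a)=(F',a)$ is a Hodge isometry $u^\perp\to H^2(K)$. It satisfies $\Phi(0,0,1)=-e$. Put
$$x=(u,F''),\qquad \mathbf q_0=(F',F')=\mathbf q+\tfrac12\delta^2 .$$

**Lemma 3.1.** *The $b_t$ are linearly independent. There is a linear map from the image of $H^6(Y)\to H^6(Y^\circ)$ to $\Lambda^2H^2(Y)$ sending $b_sc_t$ to $b_s\wedge b_t$.*

*Proof.* For $a$ in the Mukai lattice of $\operatorname{Km}A$, let $\vartheta_k(a)\in H^{2k}(Y)$ be the corresponding Künneth component of the normalized universal character. The map $\vartheta_1:\mathbf v^\perp\to H^2(Y)$ is an isomorphism [BM]. By Markman, the $\vartheta_k(a)$ generate $H^*(Y)$, and the $\vartheta_k$ are $\mathfrak{so}(\mathbf v^\perp)$-equivariant ([M1, M2]; see [Ob, §2] for stable objects).

The classes $b_t$ and $c_t$ are $\vartheta_1$ and $\vartheta_2$ of the difference of the two linearized skyscraper sheaves at $t$. These differences are independent, so the $b_t$ are too.

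The module $H^6(Y)$ contains $\Lambda^2H^2(Y)$ exactly once [GKLR]. Among monomials in the generators, only the products $\vartheta_1(a)\vartheta_2(a')$ with $a,a'\perp\mathbf v$ can have a component in this summand. So that component is a fixed nonzero multiple of $a\wedge a'$, and the antisymmetrized products span the summand.

On $P_o$, with hyperplane class $y$, the normalized universal class is
$$[\mathcal F_o^{\pm}]e^{y/2}+[\mathcal F_o^{\mp}]e^{-y/2}.\tag{3.2}$$
Its degree two part is $\mathbf v\,y^2/8$, so $\vartheta_2(a')|_{P_o}=0$ for $a'\perp\mathbf v$. Hence every $[P_o]$ is orthogonal to the summand. These classes span the kernel of restriction to $Y^\circ$, and the lemma follows. ∎

Write $\equiv$ for congruence modulo $\mathfrak g$-invariant classes.

**Lemma 3.2.** *We have $W=\{\sum a_{st}b_sb_t:\sum a_{tt}=0\}$. In $H^4(X)$,*
$$x\equiv-\tfrac34\delta^2,\qquad \mathbf q_0\equiv\tfrac12\delta^2,\qquad \sum a_{st}b_sb_t\equiv-\Big(\sum a_{tt}\Big)\delta^2 .$$

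*Proof.* The group $\Gamma=A[2]\times\hat A[2]$ acts on $X$ by translation and tensor product. It acts trivially on $V$, so it commutes with the LLV algebra and acts on $M$ by a character.

The exceptional divisor gives a Gysin map $H^2(B)\to H^4(X)$ with $\Gamma$-invariant image. This map is injective, because restricting back and integrating over the rulings is multiplication by $-2$. Now $H^2(B)$ contains the irreducible ten-dimensional Hodge structure $\operatorname{Sym}^2H^1(A)$. The irreducible Hodge substructures of $\operatorname{Sym}^2V\oplus W$ have dimension 1, 5 or 14. Hence $\Gamma$ acts trivially on $M$, and all its nontrivial eigenspaces lie in $W$.

Up to a common sign, $\Gamma$ acts on the $b_t$ by $b_t\mapsto b_{t+a}$ and $b_t\mapsto\xi(t)b_t$. Since $\operatorname{Sym}^2H^2(Y)$ injects into $H^4(Y)$, the traceless quadratic forms in the $b_t$ give 135 dimensions of nontrivial eigenspaces. They therefore fill $W$.

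Next consider the relative $R\mathcal Hom(\mathcal F,\mathcal F)$ on $Y^\circ$. Its invariant part has cohomology sheaves $\mathcal O,T_Y,\mathcal O$. Off $\Delta$, its anti-invariant part is $\mathcal O^4[-1]$, the normal bundle of $K$ in $M_v(A)$.

Along $\Delta$, the anti-invariant Ext groups have dimensions $1,6,1$, and $\operatorname{Ext}^0$ is spanned by $\operatorname{diag}(1,-1)$. The linear terms of the differentials in the minimal complex are Yoneda commutators with tangent vectors. The first identifies the normal space of $\Delta$ with the off-diagonal extensions, and the second is its Serre dual.

So the anti-invariant complex is locally the Koszul complex of $\Delta$ plus $\mathcal O^4[-1]$. Its first cohomology is locally free, hence trivial, and its $\operatorname{ch}_2$ is $[\Delta]$. Riemann–Roch for the identity and for $-1$ now gives
$$2x-\mathbf q_0=\operatorname{ch}_2(T_Y)-[\Delta],\qquad \sum b_t^2=4\big(\operatorname{ch}_2(T_Y)+[\Delta]\big).\tag{3.3}$$
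Combine this with (3.1) and the invariance of $\mathbf q$ and $\operatorname{ch}_2(T_X)$. ∎

### 3.3. Descent

Let $\mathcal K$ be an $\iota$-equivariant vector bundle of rank $r$ on $Y^\circ$. Let $\mathcal K^\pm$ be its eigenbundles on $\Delta$, of ranks $r^\pm$. Define $\mathcal K^\flat$ as the reflexive extension to $X$ of $(\rho_*\pi^*\mathcal K)^\iota$. There is an exact sequence
$$0\to\rho^*\mathcal K^\flat\to\pi^*\mathcal K\to\mathcal K^-|_D\to0.\tag{3.4}$$
With $\nu^\pm=c_1(\mathcal K^\pm)/r^\pm$, it gives
$$\kappa_2(\mathcal K^\flat)=\kappa_2(\mathcal K)+\frac{r^+r^-}{r^2}\Big(\frac{\delta^2}{2}+\delta(\nu^+-\nu^-)\Big).\tag{3.5}$$
The same formula holds after taking the product with another manifold. It also holds for a perfect complex that is a vector bundle outside a set whose preimage has codimension at least 3.

## 4. A sheaf of rank eight

### 4.1. The K3 surface

Fix $0\ne\eta\in A[2]$, and let $j:A\to A'=A/\langle\eta\rangle$. The group $\mathrm{NS}(A')$ is generated by a $(1,2)$-polarization $l$ with $j^*l=2\theta$.

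By [Ba], we may choose $\mathcal L$ of class $l$ such that the pencil $|\mathcal L|$ consists of symmetric curves and has four simple base points, forming the group $j(\eta^\perp)$. Here $\eta^\perp\subset A[2]$ is the orthogonal for the Weil pairing. The general member is smooth of genus 3. Linearize $\mathcal L$ so that its sections are invariant.

Let $Z=\operatorname{Km}A'$, with exceptional curves $E_t$. For $\lambda\in H^2(A')$, let $\bar\lambda\in H^2(Z)$ be the descended class, so that $\bar\lambda^2=\lambda^2/2$. Put
$$E=\sum_{t\in A'[2]}E_t,\qquad E'=\sum_{t\in j(\eta^\perp)}E_t,\qquad E''=\sum_{t\in j(A[2])\setminus j(\eta^\perp)}E_t .$$

The pencil defines an elliptic fibration of $Z$ with fibre class $f=\bar l-E'/2$. Its members are integral and have geometric genus at least 2. So the reducible fibres have exactly two components, of classes $E_t$ and $f-E_t$, where $t$ is not a base point.

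Let $\mathcal C\subset Z\times A'$ be the induced family of curves, and $\mathcal Z\subset\mathcal C$ the universal subscheme of length two. The section $\mathbf 0=Z\times\{0\}$ lies in the smooth locus of $\mathcal C\to Z$ and has normal bundle $\mathcal O(-f)$. Put
$$\mathcal G_0=\mathcal L\otimes I_{\mathcal Z/\mathcal C}(2\cdot\mathbf 0),\qquad \mathcal G=j^*\mathcal G_0 .$$
In K-theory,
$$[\mathcal G_0]=\mathcal L-\mathcal O(-f)-\mathcal L\otimes\mathcal O_{\mathcal Z}+\mathcal O_{\mathbf 0}(-E_0-f)+\mathcal O_{\mathbf 0}(-E_0-2f).$$
The last two terms have linearizations $+$ and $-$ respectively.

The part of $\operatorname{ch}\mathcal O_{\mathcal Z}$ of degree one on $Z$ is $(0,\Lambda,-E/2)$, where $\Lambda\cdot\lambda=2\bar\lambda$. Hence the parts of $\operatorname{ch}\mathcal G_0$ of degrees zero and one are
$$(0,l,2)\qquad\text{and}\qquad(f,\,-\Lambda,\,E/2-2\bar l-2E_0-3f).$$

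Put $\epsilon_t=-1$ at the base points and $\epsilon_t=1$ elsewhere. Through degree one, the trace of $-1$ on $\mathcal G_0$ at $t\in A'[2]$ is
$$\epsilon_t-1+f-2\epsilon_tE_t,$$
with an additional $4f$ at $t=0$.

Normalize by setting
$$G=\operatorname{ch}(\mathcal G)\,e^{-\theta+(\bar l+f)/2}=u+G'+\cdots ,$$
so that $(u,G')=0$. Let $g_t$, $t\in A[2]$, be the traces on $\mathcal G$ multiplied by $e^{(\bar l+f)/2}$. The formulas above give, for $(r,\lambda,s)\in u^\perp$,
$$\Psi(r,\lambda,s):=(G',(r,\lambda,s))=-2\,\overline{j_*\lambda}-sf-2r\sigma,$$
$$\gamma:=\tfrac14\sum_{t\in A[2]}g_t=-4+d+\cdots,$$
where
$$\sigma=\tfrac12E-\bar l-2E_0-\tfrac52f,\qquad d=2f-E''.$$

We have $f^2=\sigma^2=d\cdot f=d\cdot\sigma=0$, $f\cdot\sigma=-2$ and $d^2=-8$. Thus $\Psi(a)^2=4(a,a)$, and $d$ is orthogonal to the image of $\Psi$.

Take two copies $Z_1,Z_2$ of $Z$, and mark their classes by subscripts. Define Hodge similarities $\varphi_i:V\to H^2(Z_i)$ of factor 4 by
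$$\varphi_i\big(\Phi(r,\lambda,s)\big)=\Psi(r/2,-\lambda,2s),\qquad \varphi_1(\delta)=-d_1,\qquad\varphi_2(\delta)=d_2.\tag{4.1}$$
They send $e$ to $2f$.

**Admissible classes exist.** If $h$ is ample on $K$, then $\varphi_i(h)$ lies in the span of $f$ and $\sigma$, and $\varphi_i(h)\cdot f=2q(h,e)>0$. The class $\sigma$ has degree $-1$ on both components of each reducible fibre. So $\varphi_i(h)$ is relatively ample. Therefore $h+ne-t\delta$ is admissible for $n\gg0$ and small $t>0$.

### 4.2. Construction and stability

Let $m:A^2\to A^2$ be the map $m(p_1,p_2)=(p_1+p_2,\,p_1-p_2)$. Let $\Pi\cong(\mathbb Z/2)^3$ be generated by
$$s_0(p_1,p_2)=(p_1+\eta,p_2+\eta),\quad s_1(p_1,p_2)=(-p_1,p_2),\quad s_2(p_1,p_2)=(p_1,-p_2).$$
Under $m$, these become the identity, the transposition composed with $-1$, and the transposition. So $\Pi$ acts on $m^*(\mathcal F\boxtimes\mathcal F)$, as well as on $\mathcal G_1\boxtimes\mathcal G_2$. On $Y\times Z_1\times Z_2$ define
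$$\mathcal K=R\mathrm{pr}_*\Big((\mathcal G_1\boxtimes\mathcal G_2)\otimes^L m^*(\mathcal F\boxtimes\mathcal F)\Big)^{\Pi}\otimes\det R\mathrm{pr}_*\mathcal F .$$

Scalar automorphisms of $\mathcal F$ act trivially on $\mathcal K$, because $\chi(v)=-2$. Changing the sign of the linearization of $\mathcal F$ does not change the $\Pi$-action. Hence $\mathcal K$ is $\iota$-equivariant over $Y^\circ$.

Let $\mathfrak P$ be the pencil $j^*|\mathcal L|$. Its general member is irreducible. All members are symmetric and are smooth at the eight base points $\eta^\perp$. Consequently its reducible members have the form $\Theta_t+\Theta_{t'}$ with $t,t'\in A[2]$.

For $(C,C_1,C_2)\in|2\Theta|\times\mathfrak P^2$ put
$$\Sigma=\{(p_1,p_2)\in C_1\times C_2:\ p_1\pm p_2\in C\}.$$
Let $\mathfrak B$ be the closed locus where $\Sigma$ is infinite. Let $\mathcal R\subset|2\Theta|$ be the Kummer quartic of curves $\Theta_z+\Theta_{-z}$.

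**Lemma 4.1.** *We have $\dim\mathfrak B\le2$. Moreover, consider the part of $\mathfrak B$ where $C_1$ and $C_2$ are irreducible. The closure of its image in $|2\Theta|$ does not contain $\mathcal R$.*

*Proof. Step 1.* Let $\mathfrak B_0\subset\mathfrak B$ be the part where $C\in\mathcal R$ and both $C_i$ are irreducible. Take a point of $\mathfrak B_0$, with $C=\Theta_z+\Theta_{-z}$. Up to exchanging the factors and the sign of $z$, a curve in $\Sigma$ has the form $R+(z,0)$, where
$$R\subset\Xi=\{p_1\pm p_2\in\Theta\}.$$
Neither projection is constant on $R$, since otherwise some $C_i$ would contain a translate of $\Theta$. So $p_2(R)=C_2$ and $p_1(R)+z=C_1$.

The map $p_2:\Xi\to A$ is finite outside $A[2]$. Thus $C_2$ determines finitely many $R$. Given $R$, the linear equivalence class of $C_1$ determines $z$ up to $A[2]$, and then $C_1$ is determined.

Hence $\dim\mathfrak B_0\le1$, and $\mathfrak B_0$ has finite fibres over $\mathfrak P^2$. Since $\mathcal R$ is ample, the fibre of $\mathfrak B\to\mathfrak P^2$ is finite over a general point. It has dimension at most one whenever both $C_i$ are irreducible.

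*Step 2.* Fix any $C_1,C_2$. Only finitely many $C$ give a curve in $\Sigma$ on which some $p_i$ is a constant two-torsion point. For $p_1,p_2\notin A[2]$, the curves through $p_1\pm p_2$ form a line in $|2\Theta|$. These lines sweep out a three-dimensional incidence variety over $C_1\times C_2$.

So the fibre of $\mathfrak B$ has dimension at most two. If equality holds, all the lines belonging to some component of $C_1\times C_2$ lie on one surface. A pencil in $|2\Theta|$ has only finitely many base points, so these lines form a two-dimensional family. The surface is therefore a plane.

Suppose that $C_1$ is irreducible and the component is $C_1\times\Theta_t$. The line belonging to $(p_1,p_2)$ contains the point $\Theta_{p_1+t}+\Theta_{-p_1-t}$. The map $z\mapsto\Theta_z+\Theta_{-z}$ is the Kummer map, so planarity forces $C_1+t\in|2\Theta|$. This is impossible: $C_1+t$ passes smoothly through a two-torsion point, while members of $|2\Theta|$ have even multiplicity there.

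Thus two-dimensional fibres occur only over the finitely many pairs of reducible curves, and $\dim\mathfrak B\le2$. The last assertion follows from this bound and $\dim\mathfrak B_0\le1$. ∎

The tensor product defining $\mathcal K$ is a perfect complex of length four. Away from $\mathfrak B$, its support is finite over the base, so it is a Cohen–Macaulay sheaf. Thus $\mathcal K$ is a vector bundle there. Lagrangian fibrations are equidimensional, so the preimage of $\mathfrak B$ has codimension at least 3.

Let $\mathcal E=\mathcal K^\flat$, a reflexive sheaf on $X\times Z_1\times Z_2$. The sign of the $\iota$-action is fixed in §4.3, where we also find that the rank is 8.

**Proposition 4.2.** *$\mathcal E$ is stable for some generic admissible class.*

*Proof.* Take $(C,C_1,C_2)$ general. The points of $\Sigma$ with nontrivial stabilizer are those for which one $p_i$ is a base point.

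Suppose $p_1=t$ is a base point. The intersection is transverse there, because $C+t$ is transverse to $C_2$ and the tangent of $C_1$ at $t$ varies with $C_1$. The stabilizer $s_1$ acts by $-1$ on the fibre of $\mathcal G_1$ and trivially on the other factors. So these points contribute nothing to $\mathcal K$. The same holds for $p_2$.

The remaining points form the general fibre of the irreducible fivefold
$$\{(p_1,p_2,C):\ p_1,p_2\notin A[2],\ p_1\pm p_2\in C\}$$
over $|2\Theta|\times\mathfrak P^2$. They are reduced, and monodromy permutes them transitively. On the corresponding fibre of $Y\times Z_1\times Z_2$, the bundle $\mathcal K$ is a sum of algebraically equivalent line bundles, one for each $\Pi$-orbit.

Restrict such a line bundle to the elliptic fibre $C_i/\langle-1,\eta\rangle$ of $Z_i$. Up to a fixed twist, it becomes $\mathcal O(-\bar p_i)$. Two different orbits could therefore give the same line bundle only if $(p_1,p_2)$ and $(p_1+\eta,p_2)$ both lay in $\Sigma$. This is a proper closed condition on the fivefold.

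Now apply Lemma 2.2(b), and then Lemma 2.2(a) with a generic admissible $\omega$ and a very general large real $n$. ∎

### 4.3. Chern classes

Put
$$I(a_1,a_2,a_3,a_4)=\int_{A^2}a_1(p_1)\,a_2(p_2)\,a_3(p_1+p_2)\,a_4(p_1-p_2).$$
For four classes in $H^2(A)$,
$$I=2(a_1a_3)(a_2a_4)+2(a_1a_4)(a_2a_3)-(a_1a_2)(a_3a_4).$$
To see this, expand and compare with the integral having $p_1+p_2$ in both of the last two slots.

For $a=(r,\lambda,s)$ and $a'=(r',\lambda',s')$, put $\langle a',a\rangle=\lambda'\lambda+\frac12s'r+2r's$. Evaluating point classes directly gives
$$I(a,u,u,u)=I(u,u,a,u)=24(u,a).$$
For $a,a'\in u^\perp$ it also gives
$$I(u,u,a,a')=I(a,a',u,u)=-8(a,a'),\qquad I(a',u,a,u)=16\langle a',a\rangle .$$

The normalizing twists on $A$ cancel, since $m^*(\theta_1+\theta_2)=2\theta_1+2\theta_2$. We normalize $\operatorname{ch}\mathcal K$ by the remaining twists from the base, which do not affect $\kappa$.

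Let $\psi^2$ be the Adams operation, which multiplies total degree $k$ by $2^k$. It computes the trace of a transposition on a tensor square. Equivariant Riemann–Roch gives, through degree three,
$$8\operatorname{ch}\mathcal K=I(G_1,G_2,F,F)+\gamma_2\!\int_A\!G_1\psi^2F+\gamma_1\!\int_A\!G_2\psi^2F+\frac1{16}\sum_{t,t'}g_{1,t}\,g_{2,t'}\,\tau_{t+t'}^2 .$$
These four terms come from $1,s_2,s_1,s_1s_2$. The only other element with fixed points is $s_0s_1s_2$. Its contribution is a product of four traces of rank zero, so it starts in degree four.

Omit multiples of the point classes of the $Z_i$, which are invariant. Through degree two,
$$\int_AG_i\,\psi^2F=16+8x+4\langle G_i',F'\rangle .$$
Therefore
$$\begin{aligned}8\operatorname{ch}\mathcal K={}&64+16(d_1+d_2)-16x-8\mathbf q_0+2\sum_{t\in\eta^\perp}b_t^2\\&+16\langle G_1',F'\rangle+16\langle G_2',F'\rangle-8(G_1',G_2')+\cdots .\end{aligned}\tag{4.2}$$
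In particular, $\mathcal K$ has rank 8.

Over the double cover $B\setminus B[2]$ of $\Delta$, we have $\mathcal F=\mathcal F_+\oplus\mathcal F_-$. The normalized characters of the summands are $F/2\pm\zeta$, where $\zeta$ has odd degree on both $B$ and $A$.

The involution acts through $\operatorname{diag}(1,-1)$. Choose its sign so that $\mathcal K^+$ comes from the blocks $\mathcal F_\pm\boxtimes\mathcal F_\pm$ and $\mathcal K^-$ from the mixed blocks. The stabilizers of individual blocks are $\langle s_0,s_2\rangle$ and $\langle s_0,s_1\rangle$ respectively. Riemann–Roch for these groups gives, in all degrees,
$$4(\operatorname{ch}\mathcal K^+-\operatorname{ch}\mathcal K^-)=2I(G_1,G_2,\zeta,\zeta)+\frac{\gamma_2}2\!\int_A\!G_1\psi^2F-\frac{\gamma_1}2\!\int_A\!G_2\psi^2F.\tag{4.3}$$

Exchanging $p_1$ and $p_2$ shows that $I(a,a',\zeta,\zeta)$ is antisymmetric in the even classes $a,a'$. In particular $I(u,u,\zeta,\zeta)=0$. It follows that $r^\pm=4$ and $\nu^+-\nu^-=(d_2-d_1)/2$.

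**Proposition 4.3.** *The class $\kappa_2(\mathcal E)$ is $\mathfrak g$-invariant. Its component in $V\otimes H^2(Z_i)$ is $-\frac14(1\otimes\varphi_i)\mathbf q$.*

*Proof.* By (3.5), descent adds $\delta^2/8+\delta(d_2-d_1)/8$ to $\kappa_2(\mathcal K)$. By (4.2) and Lemma 3.2, the component in $H^4(X)$ is
$$\frac{-16x-8\mathbf q_0+2\sum_{\eta^\perp}b_t^2}{64}+\frac{\delta^2}8\equiv\frac{12-4-16}{64}\,\delta^2+\frac{\delta^2}8=0 .$$

By (4.1), we have $\langle G_i',F'\rangle=-(1\otimes\varphi_i)\mathbf q_0$, where $\mathbf q_0=\mathbf q+\frac12\delta\otimes\delta$. So the three mixed components are
$$\tfrac14\langle G_1',F'\rangle-\tfrac18\delta d_1=-\tfrac14(1\otimes\varphi_1)\mathbf q,$$
$$\tfrac14\langle G_2',F'\rangle+\tfrac18\delta d_2=-\tfrac14(1\otimes\varphi_2)\mathbf q,$$
$$-\tfrac18(G_1',G_2')-\tfrac1{16}d_1d_2=-\tfrac18(\varphi_1\otimes\varphi_2)\mathbf q .$$
All three are invariant. ∎

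**Proposition 4.4.** *The class $\kappa_4(\mathcal E)$ has a nonzero component in $M\otimes H^2(Z_1)\otimes H^2(Z_2)$.*

*Proof.* By Lemma 4.1, $\mathcal K$ is locally free on a product of Zariski open sets whose first factor meets $\Delta$. Shrink the open sets in the $Z_i$ so that all divisor classes vanish on them. The $T(Z_i)$ still inject into their cohomology.

On this locus, (3.4) gives
$$\kappa(\mathcal E)|_D=\tfrac18\big(e^{\delta/2}\operatorname{ch}\mathcal K^++e^{-\delta/2}\operatorname{ch}\mathcal K^-\big).$$
Integrate over the rulings of $D$, on which $\delta$ has degree $-1$. By (4.3), the resulting component of degree $(1,1,1)$ on $B\times Z_1\times Z_2$ is
$$-\tfrac1{32}\,I(G_1',G_2',\zeta,\zeta).$$

The class $G'$ identifies $T$ with $T(Z)$. So this component is given by the Hodge morphism
$$\Lambda^2T\to H^2(B),\qquad a\wedge a'\mapsto I(a,a',\zeta,\zeta).$$
We claim that this morphism is nonzero.

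The family $\mathcal F_+$ consists of translates of $\mathcal O_\Theta$ twisted by elements of $\operatorname{Pic}^0A$. In the part of $\zeta$ linear in $H^1(B)$, the translation coordinates give a basis of $H^1(A)$, up to terms in $H^3(A)$. The $\operatorname{Pic}^0$ coordinates give a basis of $\theta H^1(A)=H^3(A)$.

It therefore suffices to find $a,a'\in T$, $\alpha\in H^1(A)$ and $\alpha'\in H^3(A)$ with $I(a,a',\alpha,\alpha')\ne0$. Choose a basis of $H^1(A)$ with $\theta=x_1x_3+x_2x_4$. Then
$$I(x_1x_2,\ x_3x_4,\ x_1,\ x_2x_3x_4)=\pm1 ,$$
which proves the claim.

The Hodge structure $\Lambda^2T$ is irreducible of dimension ten. Its image thus contains no divisor class, and survives restriction to any nonempty Zariski open subset of $B$. Consequently $\kappa_4(\mathcal E)$ induces a nonzero Hodge morphism $\Lambda^2T\to H^4(X)$. As in Lemma 3.2, its image lies in $M$. ∎

## 5. Sheaves of rank four

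We now prove that $W$ and $N$ consist of algebraic classes on every projective deformation.

The six two-torsion points of $\Theta_a$ form a $(16,6,2)$ difference set. We use the following consequences.

- Two distinct $\Theta_a$ share exactly two of these points.
- Each nonzero element of $A[2]$ is the difference of exactly one unordered pair in $\Theta_a$.
- The sum of a nontrivial character over the six points is $\pm2$. In particular, the $16\times16$ incidence matrix is invertible.

For $o=(a,\xi)$, linearize $\mathcal F_o$ so that its trace is $2\xi(t)$ at $t\in\Theta_a\cap A[2]$. On $Y\setminus P_o$, the relative $\operatorname{Ext}^1(\mathcal F_o,\mathcal F)$ is a vector bundle, with eigenbundles $V_o^\pm$. Define
$$\ell_o=\tfrac14\sum_{t\in\Theta_a}\xi(t)b_t,\qquad \ell_o'=\tfrac14\sum_{t\in\Theta_a}\xi(t)c_t,\qquad k_o=\tfrac18\sum_{t\notin\Theta_a}\xi(t)b_t .$$
Riemann–Roch gives the normalized characters $2\mp\ell_o+(x/4\mp\ell_o')+\cdots$. Hence $V_o^\pm$ has rank two, and
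$$\kappa_2(V_o^\pm)=\tfrac18(x-\ell_o^2)\mp\tfrac12\ell_o' .\tag{5.1}$$
By Lemma 3.1, $\ell_o'\ne0$.

Put
$$U_o=V_o^+\otimes\det\big(R\mathrm{pr}_*(\mathcal F\otimes L_\xi)^+\big).$$
Then $\iota^*U_o$ is a twist of $V_o^-$. The anti-invariant part of $c_1(U_o)/2$ is
$$-\tfrac12\ell_o+\tfrac18\sum_t\xi(t)b_t=k_o .$$
Using the actions that exchange the factors, define two sheaves of rank four on $X$:
$$\mathcal E_o=(U_o\otimes\iota^*U_o)^\flat,\qquad \mathcal E'_o=(U_o\oplus\iota^*U_o)^\flat .$$

**Proposition 5.1.** *All these sheaves have invariant $\kappa_2$, and they are stable for a common generic Kähler class.*

*Proof.* The eigenbundles on $\Delta$ are $(\operatorname{Sym}^2U_o,\Lambda^2U_o)$ in the first case and $(U_o,U_o)$ in the second. In both cases $\nu^+=\nu^-$.

Lemma 3.2 gives $\ell_o^2\equiv-\frac38\delta^2$ and $k_o^2\equiv-\frac5{32}\delta^2$. By (3.5) and (5.1),
$$\kappa_2(\mathcal E_o)=\tfrac14(x-\ell_o^2)+\tfrac3{32}\delta^2\equiv0,$$
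$$\kappa_2(\mathcal E_o')=\tfrac18(x-\ell_o^2)+\tfrac12k_o^2+\tfrac18\delta^2\equiv0 .$$

A general $C\in|2\Theta|$ meets $\Theta_a$ in two pairs $\pm z_1,\pm z_2$, which are exchanged by monodromy. On the fibre $\operatorname{Pic}^1(C/\pm1)$, each $V_o^\pm$ is the sum of the Poincaré line bundles at $z_1$ and $z_2$.

Choose an ample class $h+\nu$ on $Y$, with $h$ ample on $K$ and $\nu$ anti-invariant. By Lemma 2.2, after adding a large multiple of $e$ to $h$, all the $V_o^\pm$ are both $\mu_h$-stable and $\mu_{h+\nu}$-stable. Here sheaves are extended reflexively to $Y$.

The sheaves $U_o$ and $\iota^*U_o$ are $\mu_h$-stable of equal slope. They are not isomorphic, because $k_o\ne0$. So every proper saturated nonzero $\iota$-invariant subsheaf of their sum has smaller $\mu_h$-slope.

For the tensor product we use $h+\nu$. The traceless endomorphism sheaves $\mathcal End_0V_o^\pm$ are polystable, self-dual and of rank three. If one of them were not stable, it would have a self-dual summand of rank one. That summand would be trivial, contradicting the simplicity of $V_o^\pm$.

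Thus both are stable. They are not isomorphic, by (5.1) and $\ell_o'\ne0$. Hence the polystable sheaf $U_o\otimes\iota^*U_o$ is simple, and so stable. On $\iota$-invariant subsheaves, $\mu_{h+\nu}=\mu_h$.

Since $q(\delta,h)=0$, it follows that $\mathcal E_o$ and $\mathcal E_o'$ are $\mu_h$-stable. Apply Lemma 2.2(a) to this finite collection of sheaves. ∎

**Proposition 5.2.** *The differences $\kappa_2(\mathcal E_o)-\kappa_2(\mathcal E_{o'})$ span $W$. The classes $\kappa_3(\mathcal E_o)$ and $\kappa_3(\mathcal E_o')$ together span $N$.*

*Proof.* **The space $W$.** Apply Fourier inversion in $\xi$ to the classes $\ell_o^2$. This produces every $b_sb_t$ with $s\neq t$, and every sum $\sum_{t\in\Theta_a}b_t^2$. By invertibility of the incidence matrix, the $\ell_o^2$ span all quadratic forms in the $b_t$. They all have the same trace, so their differences span $W$.

**The family $\mathcal E_o'$.** By Proposition 2.1, all the classes $\kappa_3$ lie in $N$. Consider the map $\pi_*\rho^*:H^6(X)\to H^6(Y^\circ)$.

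For both families, (3.4) shows that descent changes $\kappa_3$ only by a class of the form $\delta\cdot\pi^*(\cdot)$. Here we use $\nu^+=\nu^-$ and $\delta^2=-[\Delta]$. Such classes are killed by $\pi_*$. Since $\kappa_3$ vanishes for bundles of rank two, (5.1) gives
$$\pi_*\rho^*\kappa_3(\mathcal E_o)=0,\qquad \pi_*\rho^*\kappa_3(\mathcal E_o')=-\tfrac12k_o\ell_o' .$$

Apply Fourier inversion in $\xi$ to the classes $k_o\wedge\ell_o$. For each $z\ne0$ this produces $\sum_{t\in\Theta_a}b_{t+z}\wedge b_t$, since the terms with both indices in $\Theta_a$ cancel. So the $k_o\wedge\ell_o$ span all the $b_s\wedge b_t$.

By Lemma 3.1, the image of the second family therefore has dimension at least 120. As $\dim N=240$, it remains to show that the $\kappa_3(\mathcal E_o)$ span at least 120 dimensions.

**The family $\mathcal E_o$.** We pair it with the quadrics. Let $o'=(a',\xi')\ne o$, and let $y$ be the hyperplane class of $P_{o'}$. Work over a small conical neighbourhood of $o'$ in $K$.

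By (3.2), up to a common sign, $b_t=2\xi'(t)y$ for $t\in\Theta_{a'}$, and $b_t=0$ otherwise. In particular $\iota^*y=-y$. Also $\operatorname{ch}_2(T_Y)=4y^2$ near $P_{o'}$, since $P_{o'}$ is Lagrangian. Then (3.3) gives $[\Delta]=2y^2$, that is,
$$y^2=-\tfrac12\delta^2 .$$

On $P_{o'}$, the universal extension shows that $U_o$ is a twist of $\mathcal O\oplus\mathcal O(\varepsilon)$ with $\varepsilon\in\{0,1\}$. We have $\varepsilon=0$ exactly when $\ell_o|_{P_{o'}}\ne0$. By the properties of the difference set, this says
$$1-2\varepsilon=(\xi\xi')(a-a').$$

The conormal bundle of $P_{o'}$ is $T_{\mathbb P^3}$, and $H^1(\operatorname{Sym}^kT_{\mathbb P^3}(i))=0$ for $i\ge-1$. By the theorem on formal functions, the splitting of $U_o$ extends to a neighbourhood of $P_{o'}$.

Near $Q_{o'}$, therefore, $\mathcal E_o$ is the sum of two line bundles with $c_1=0$ and a reflexive sheaf $\mathcal S$ of rank two. The sheaf $\mathcal S$ is the descent of $L\oplus\iota^*L$, where $c_1(L)=\varepsilon y$. By (3.4) and (3.5),
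$$c_1(\mathcal S)=-\delta,\qquad \kappa_2(\mathcal S)=\tfrac12\varepsilon y^2+\tfrac18\delta^2=\tfrac18(1-2\varepsilon)\delta^2 .$$

By Proposition 2.1(a), $\mathcal S$ is locally free outside codimension four, so $\kappa_3(\mathcal S)=0$. Thus, near $Q_{o'}$,
$$\kappa_3(\mathcal E_o)=-\tfrac18\,\delta\,\kappa_2(\mathcal S)=-\tfrac1{64}(1-2\varepsilon)\,\delta^3 .$$
The class $-\delta$ is ample on $Q_{o'}$, and $\Gamma$ permutes the quadrics transitively. Hence there is a constant $c\ne0$ with
$$\int_{Q_{o'}}\kappa_3(\mathcal E_o)=c\,(\xi\xi')(a-a')\qquad(o\ne o').$$

The diagonal entries of this pairing are all equal, because $\Gamma$ permutes the $\mathcal E_o$ compatibly, up to twists. The matrix $\big((\xi\xi')(a-a')\big)$ has eigenvalues $16$ and $-16$, with multiplicities 136 and 120. After adding any scalar matrix, its rank is still at least 120. ∎

## 6. Proofs of the main results

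*Proof of Theorem A.* Let $X$ now be any projective OG6 manifold.

By Propositions 2.1, 5.1 and 5.2, the spaces $W$ and $N$ of $X$ consist of algebraic classes. We use here that a single deformation serves for all the sheaves of §5.

By Propositions 2.1, 4.2 and 4.3, there are projective K3 surfaces $S_1,S_2$ such that the transported classes $\kappa_2(\mathcal E)$ and $\kappa_4(\mathcal E)$ are algebraic and $\mathfrak g$-invariant on $X\times S_1\times S_2$. Put $S=S_1$.

The mixed component $-\frac14(1\otimes\varphi_i)\mathbf q$ of $\kappa_2$ induces a surjection $H^2(S_i)\to V$, proportional to $\varphi_i^{-1}$ on $T(S_i)$. Its transpose, preceded by multiplication by the fourth power of an ample class, is a nonzero multiple of $\varphi_i$ on $T(X)$. This proves (1). It also shows that $T(S_2)$ is the image of $T(S)$ under an algebraic correspondence.

The class $\kappa_4$ induces an equivariant algebraic map
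$$H^2(S_1)\otimes H^2(S_2)\to H^4(X).$$
Its projection to $M$ is nonzero by Proposition 4.4. It is therefore surjective onto $M$, which is irreducible.

The spaces $V,M,W,N$ generate the cohomology ring. Taking products, we find that $H^k(X)$ for $k\le6$ is spanned by images of algebraic correspondences from $S^3$. By hard Lefschetz, the same holds in all degrees.

We conclude by a standard argument (compare [Ar, CM]). Let $\alpha:H\to H^k(X)$ be an algebraic surjection, where $H$ is a finite sum of Tate twists of cohomology groups of $S^3$. The Lefschetz standard conjecture holds for $S^3$. So there is an algebraic isomorphism $\beta:H^\vee\to H$ that defines a polarization of $H^\vee$.

A polarization is nondegenerate on every Hodge substructure. Hence
$$\alpha\beta\alpha^t:H^{12-k}(X)\to H^k(X)$$
is an algebraic isomorphism. By Kleiman's criterion [Kl, Thm. 2.9], $X$ satisfies the Lefschetz standard conjecture. Over $\mathbb C$, this implies the other standard conjectures.

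The inverse of $\alpha\beta\alpha^t$ is then algebraic, by Cayley–Hamilton. So $\alpha$ has an algebraic right inverse, which proves (2). ∎

*Proof of Corollary B.* Statement (1) combines Theorem A with the results recalled in §1.

Tensoring the splittings of Theorem A(2) proves the first sentence of (2). Together with [OA], it also proves (3).

Finally, suppose that $\operatorname{End}_{\rm Hdg}T(X)=\mathbb Q$ and $\dim T(X)\ge4$. By Zarhin's theorem, the Hodge group of $T(S)$ is $SO(T(S))$. Its only invariants in $T(S)^{\otimes k}$, for $1\le k\le3$, are the multiples of the dual intersection form, which comes from the diagonal. So the Hodge conjecture holds for $S^3$, and hence for $X$. ∎
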